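\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Log}{\operatorname{Log}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\title{Oscillating wandering domains of elementary entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known entire functions with an oscillating wandering domain were built for the purpose, by approximation or by quasiconformal surgery, using infinitely many free parameters. We show that such domains already occur for elementary functions. For example, $\lambda(\sin z/z)^2$ has an oscillating wandering domain for a dense set of parameters $\lambda$ in the activity locus of its asymptotic value. These functions have bounded singular set, and they have no wandering domains when $\lambda$ is real. The result follows from a criterion for one-parameter families in the Eremenko--Lyubich class, which also applies to $e^{-z^2}\cos z+a$ and to Riemann's $\Xi$-function plus a constant. We also prove that all six types of simply connected oscillating wandering domain are realised by elementary functions in the Eremenko--Lyubich class.
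\end{abstract}

\section{Introduction}

Let $f$ be a transcendental entire function. Its Fatou set $F(f)$ is the largest open set on which the iterates $f^n$ form a normal family, and its Julia set is $J(f)=\C\setminus F(f)$; see \cite{Ber} for the basic theory. A component of $F(f)$ is a \emph{wandering domain} if its forward images lie in pairwise distinct components. Rational maps have none, by Sullivan's theorem \cite{Sul}, and the first transcendental example is due to Baker \cite{Bak}. It was proved recently that orbits in a wandering domain are never bounded \cite{DPU,PRW,Ye}. So a wandering domain is either \emph{escaping}, if its orbits tend to $\infty$, or \emph{oscillating}, if they accumulate both at $\infty$ and at a finite point.

Escaping wandering domains occur for functions as simple as $z+\sin z+2\pi$. Oscillating ones have been much harder to find. Eremenko and Lyubich \cite{EL87} obtained the first by approximation theory. Evdoridou, Rippon and Stallard \cite{ERS} refined that method to realise all six types of oscillating domain allowed by the classification in \cite{BEFRS}.

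The problem is of particular interest in the Eremenko--Lyubich class $\cB$ of transcendental entire functions whose set $S(f)$ of singular values is bounded. Such functions have no escaping wandering domains, and no wandering domains at all if $S(f)$ is finite \cite{EL92,GK}. The question whether wandering domains exist in $\cB$ was settled by Bishop \cite{Bis} using quasiconformal folding. Further examples were given in \cite{FJL,Laz}, and Mart\'i-Pete and Shishikura \cite{MS} obtained examples of finite order by surgery.

All these constructions produce the function together with its wandering domain, and they use a new degree of freedom for each return of the orbit. Mihaljevi\'c-Brandt and Rempe-Gillen \cite{MR} observed that every explicit example of a wandering domain is escaping, and to our knowledge this has remained the case. Here we show that a single complex parameter is enough, in a family given in advance. In particular,
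\[
z\mapsto\lambda\Big(\frac{\sin z}{z}\Big)^2
\]
has an oscillating wandering domain for suitable $\lambda\in\C$.

We consider families
\begin{equation}\label{family}
f_t=\alpha(t)\,g+\beta(t),\qquad t\in\Lambda,
\end{equation}
where $g\in\cB$, the functions $\alpha$ and $\beta$ are holomorphic in a domain $\Lambda\subset\C$, and $\alpha$ has no zeros. The critical values of $g$ will accumulate at $0$, so those of $f_t$ accumulate at $\beta(t)$. The \emph{activity locus} $\cA$ is the set of points of $\Lambda$ at which the functions
\[
\xi_m(t)=f_t^m(\beta(t)),\qquad m\ge0,
\]
fail to form a normal family. It is the analogue of the boundary of the Mandelbrot set. We write $D(z,r)$ for an open disc and $\D=D(0,1)$. Our main result is proved in Section~3.

\begin{thm}[Main construction]\label{main}
Let $f_t$ be as in \eqref{family}, let $R_0>\max\{|v|:v\in S(g)\}$, and let $\nu\ge1$ be an integer such that $g$ has local degree at least $\nu$ at $\beta(t)$ for every $t$. Suppose that there are critical points $z_n\to\infty$ of $g$ with $v_n=g(z_n)\ne0$, points $y_n$ with $|g(y_n)|=R_0$, and numbers
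\[
0<\rho_n\le |z_n|/4,\qquad \log\log|z_n|\le s_n\le s_{n+1}\le\tfrac32s_n,
\]
such that, for all large $n$,
\begin{itemize}
\item[\rm(i)] $|g(z)-v_n|\le|v_n|/2$ for $z\in D(z_n,\rho_n)$;
\item[\rm(ii)] $|y_n-z_n|\le e^{s_n}\rho_n$ and $\rho_n|g'(y_n)|\le e^{s_n}$;
\item[\rm(iii)] $|v_{n-1}/v_n|^\nu\ge\exp(s_n^3)\,|z_{n+1}|/\rho_{n+1}$.
\end{itemize}
Then, for all $t$ in a dense subset of $\cA$, the function $f_t$ has an oscillating wandering domain whose orbit contains $z_n$ for all large $n$.
\end{thm}

Conditions (i)--(iii) involve no iteration, and they need only hold along a sparse sequence of critical points. In Section~4 we check them for some classical functions.

\begin{thm}\label{families}
In each of the following families the activity locus is non-empty and contains a dense set of parameters for which there is an oscillating wandering domain. Here $\lambda\in\C\setminus\{0\}$, $a\in\C$ and $p$ is a fixed integer.
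\begin{itemize}
\item[\rm(a)] $\lambda(\sin z/z)^p$, where $p\ge2$;
\item[\rm(b)] $(\sin z/z)^p+a$ and $\lambda(\sin\sqrt z/\sqrt z)^p$, where $p\ge4$;
\item[\rm(c)] $e^{-z^2}\cos z+a$ and $\Xi(z)+a$, where $\Xi$ is Riemann's $\Xi$-function.
\end{itemize}
All these functions belong to $\cB$.
\end{thm}

A function in (a) has no wandering domains if $\lambda$ is real \cite[Theorem~1.3]{MR}, or if $0$ lies in its Fatou set \cite[Theorem~1.1]{Ye}. The second family in (b) has order $1/2$, the least possible in $\cB$.

\begin{rem*}
The parameters are obtained as limits, not in closed form. For the powers of $\sin z/z$, condition (iii) is essentially $L_{n+1}<\nu p\,(L_n-L_{n-1})$, where $L_n=\log|z_n|$, and this leads to the restriction $\nu p\ge4$. We do not know whether $\lambda\sin z/z+a$ can have a wandering domain.
\end{rem*}

The authors of \cite{ERS} raised the problem of determining the types of the wandering domains constructed in $\cB$. In Section~6 we show that every type occurs in $\cB$, using preliminary results from Section~5, where the terminology is recalled.

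\begin{thm}\label{types}
Prescribe one of the types contracting, semi-contracting and eventually isometric. For a dense set of $\lambda$ in the activity locus of $\lambda(\sin z/z)^2$, both
\[
\lambda\Big(\frac{\sin z}{z}\Big)^2\qquad\text{and}\qquad\lambda^2\Big(\frac{\sin\sqrt z}{\sqrt z}\Big)^4
\]
have a bounded, simply connected, oscillating wandering domain of that type. Its orbits converge to the boundary for the first function and have bungee behaviour for the second. Thus all six types are realised by elementary functions in $\cB$.
\end{thm}

The itinerary of our wandering domain is of the kind introduced in \cite{EL87} and used in \cite{Bis,MS,ERS}. A small disc about $z_n$ is mapped close to $\beta(t)$, follows the orbit of $\beta(t)$ for a long time, and then arrives at $z_{n+1}$. The difficulty is that the critical values cannot be moved independently. We therefore adjust the \emph{derivative} along the orbit of $\beta(t)$, so that the given difference between $\beta(t)$ and $f_t(z_n)$ is magnified to the difference that we need. Lemma~\ref{tune} shows that this can be done with high precision while shrinking the set of available parameters only moderately.

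Nested choices of parameters were used to find wandering domains of $p$-adic polynomials by Benedetto \cite{Ben}, and of H\'enon maps by Berger and Biebler \cite{BB}. The rescaling to quadratic maps in Section~5 is in the spirit of \cite{McM}; see \cite{AD} for an escaping example of such a rescaling.

\section{Preliminary results for Theorem \ref{main}}

Fix $t_0\in\cA$ and a disc $T$ centred at $t_0$, as small as we wish. We shrink $T$ finitely many times, always so that the objects introduced are holomorphic for $t$ in a neighbourhood of $\overline T$. Constants $C$ and $O(\cdot)$ terms are uniform for $t\in T$. We often suppress $t$, and primes denote derivatives in the dynamical variable.

We use the following facts from \cite{EL92}. If $R>\max\{|v|:v\in S(g)\}$, then each component of $\{|g|>R\}$ is the image of $\{\Re\zeta>\log R\}$ under a conformal map $\phi$ with $g\circ\phi=\exp$. If also $|g(0)|<R$, then $\psi=\log\phi$ satisfies
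\begin{equation}\label{EL}
|\psi'(\zeta)|\le\frac{4\pi}{\Re\zeta-\log R}.
\end{equation}
Also, the Fatou components of a function in $\cB$ are simply connected.

Our first lemma gives a repelling fixed point whose linearising function has an inverse branch near $\infty$.

\begin{lem}\label{lin}
There are holomorphic functions $q,\mu$ on $T$, a domain $\Omega$ containing a right half-plane with $\Omega+2\pi i\subset\Omega$, entire functions $\Phi_t$ and univalent functions $\chi_t:\Omega\to\C$, both depending holomorphically on $t$, such that
\begin{itemize}
\item[\rm(a)] $f_t(\Phi_t(w))=\Phi_t(\mu w)$, $\Phi_t(0)=q$, $\Phi_t'(0)\neq0$, $|\mu|\ge2$ and $|g(q)|\ge2R_0$;
\item[\rm(b)] $\Phi_t(\chi_t(w))=e^w$ and $|\Phi_t(\mu^{-k}\chi_t(w))|>2$, for $w\in\Omega$ and $k\ge0$;
\item[\rm(c)] $0\in\chi_t(\Omega)$, and $w\mapsto\chi_t(\chi_t^{-1}(w)+2\pi i)$ is not affine.
\end{itemize}
\end{lem}

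\begin{proof}
Take $R>\max\{R_0,|g(0)|\}$, take $\psi$ as above, and put $\Pi=\{\Re\zeta\ge\log R+1\}$. Since $\phi(\Pi)$ is closed in $\C$, we have $\Re\psi(\zeta)\to+\infty$ as $\zeta\to\infty$ in $\Pi$. For an integer $j$, let
\[
\ell_t(w)=w+\Log(1-\beta e^{-w})-\log\alpha+2\pi ij,\qquad\Psi_t=\psi\circ\ell_t .
\]
By \eqref{EL} there is $a>1$, independent of $j$, such that on $\{\Re w>a\}$ the map $\ell_t$ is univalent with values in $\Pi$ and $|\Psi_t'|\le1/2$. Note that $f_t(\exp\Psi_t(w))=e^w$.

The set $\Sigma=\{\zeta\in\Pi:\Re\psi(\zeta)\le a+1\}$ is compact. Choose $b>a$ so that $\ell_t(w)\notin\Sigma$ for $\Re w>b$ and all $j$. Next choose $c$ so that the compact set $\psi(\Pi)\cap\{\Re w\le b\}$ lies in $\{\Im w>-c\}$, and let
\[
\Omega=\{\Re w>b\}\cup\{\Re w>a,\ \Im w>-c\}.
\]
Finally fix $j$ so large that $\ell_t(\Omega)\cap\Sigma=\emptyset$. Then $\Psi_t$ maps $\Omega$ into the closed set $\psi(\Pi)\cap\{\Re w\ge a+1\}\subset\Omega$. Being a contraction, it has a fixed point $w_*(t)$ attracting all of $\Omega$, and $w_*$ is holomorphic.

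Put $q=e^{w_*}$, $\mu=1/\Psi_t'(w_*)$ and $\chi_t=\lim\mu^k(\Psi_t^k-w_*)$. This Koenigs function is univalent, and $\chi_t\circ\Psi_t=\chi_t/\mu$. The function $\Phi_t=\exp\circ\chi_t^{-1}$ satisfies the functional equation in (a), which extends it to $\C$. Parts (a) and (b) follow, since $q\in\phi(\Pi)$ and $\Phi_t(\mu^{-k}\chi_t(w))=\exp\Psi_t^k(w)$.

Suppose that the map in (c) is affine. Then $\chi_t''/\chi_t'$ has period $2\pi i$. It is $O(1/\Re w)$ as $\Re w\to+\infty$, by Koebe's theorem, so it is a holomorphic function of $e^{-w}$ vanishing at $0$. Hence $\chi_t'$ tends uniformly to a non-zero limit as $\Re w\to+\infty$. This contradicts $\chi_t'(\Psi_t(w))\Psi_t'(w)=\chi_t'(w)/\mu$, because $\Re\Psi_t(w)\to+\infty$ and $\Psi_t'(w)\to0$ as $w\to+\infty$.
\end{proof}

By a \emph{branch} we mean a holomorphic map $T\times\D\to\D$, $(t,w)\mapsto G_t(w)$, which is injective in $w$ and satisfies
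\[
f_t^m(\Phi_t(G_t(w)))=\Phi_t(w)
\]
for some $m\ge0$. Compositions of branches are branches, and $E(w)=w/\mu$ is a branch.

\begin{lem}\label{three}
After shrinking $T$, there are branches $B_0,B_1,B_2$ such that, for $t\in\overline T$, we have $B_0''(0)\ne0$ and the numbers $B_1(0),B_2(0)$ are linearly independent over $\R$.
\end{lem}

\begin{proof}
We work at $t=t_0$. Call a holomorphic germ $\gamma$ at $0$ \emph{admissible} if $\Phi(\mu^m\gamma(w))=\Phi(w)$ for some $m\ge0$. Then $\gamma'(0)$ and $\Phi'(\mu^m\gamma(0))$ are non-zero. So $\gamma$ continues holomorphically to nearby $t$, and $\mu^{-k}\gamma(\mu^{-k}w)$ is a branch for all large $k$. It is therefore enough to find admissible germs with the stated properties.

The germ $\gamma$ in Lemma~\ref{lin}(c) is admissible with $m=0$, and $b_0=\gamma(0)\ne0$. If $\gamma''(0)=0$, then $\gamma(\mu^{-k}\gamma(w))$ is admissible and has non-zero second derivative at $0$ for large $k$, since $\gamma''(\mu^{-k}b_0)\ne0$. This gives $B_0$.

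Let $Z$ be the set of values at $0$ of admissible germs. We claim that $Z$ meets every open set $V$ that meets $\Phi^{-1}(J(f))$. For large $k$ the point $p_k=\Phi(\mu^{-k}b_0)$ is close to $q$ and different from $q$, with $f^k(p_k)=q$ and $(f^k)'(p_k)\ne0$. By Montel's theorem there is $m$ such that $f^m\circ\Phi$ takes the value $q$ in $V$. For large $k$ it then takes the value $p_k$ at a non-critical point $x\in V$. So $x$ is a simple $q$-point of $f^{m+k}\circ\Phi$, and hence $x\in Z$.

If $Z$ lay in a line through $0$, then so would $\Phi^{-1}(J(f))$. Since $\Phi$ omits at most one value, $J(f)$ would have Hausdorff dimension at most $1$. But Julia sets in $\cB$ have dimension greater than $1$, by a theorem of Stallard \cite{Sta}. This gives $B_1$ and $B_2$.
\end{proof}

The next lemma is the key to the construction. It says that every sufficiently small complex number is, to high relative accuracy, the derivative of a branch.

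\begin{lem}\label{tune}
There is a constant $C_0$ with the following property. If $t\in T$, $s\ge C_0$ and $0<|A|\le\exp(-C_0s^2)$, then there is a composition $W$ of the branches $E,B_0,B_1,B_2$ such that, for this value of $t$,
\[
|W_t'(w)/A-1|\le e^{-s}\quad\text{and}\quad|W_t(w)|\le|A|\exp(C_0s^2),\qquad w\in\D.
\]
\end{lem}

\begin{proof}
For $j=1,2$ and large $k$, put
\[
\tau_{kj}=\Log\frac{B_0'(\mu^{-k}B_j(0))}{B_0'(0)} .
\]
As $k\to\infty$, we have $\mu^k\tau_{kj}\to B_j(0)B_0''(0)/B_0'(0)$ uniformly in $t$. By Lemma~\ref{three}, there are $k_0\geq1$ and $C$ such that, for $k\ge k_0$, we have $|\tau_{kj}|\le C|\mu|^{-k}$, and every $\zeta\in\C$ is a real linear combination of $\tau_{k1},\tau_{k2}$ with coefficients of modulus at most $C|\mu|^k|\zeta|$. Rounding these coefficients to integers leaves a remainder of modulus at most $C|\mu|^{-k}$.

Let $M=\lceil4s\rceil$, so that $|\mu|^{-M}\le e^{-2s}$, and carry out this rounding successively for $k=k_0,\dots,M$. We obtain an integer $D$, independent of $s$ and $t$, such that every $\zeta$ with $|\zeta|\le\log|\mu|+\pi$ can be written as
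\begin{equation}\label{digits}
\zeta=\sum_{k=k_0}^M\sum_{j=1}^2n_{kj}\tau_{kj}+O(e^{-2s}),\qquad n_{kj}\in\mathbb Z,\quad|n_{kj}|\le D.
\end{equation}

For $k_0\le k\le M$ consider the branch $Q_{kj}=B_0\circ E^k\circ B_j\circ E^{2M-k}$. Uniformly on $\D$,
\[
Q_{kj}'=c_j\exp\big(\tau_{kj}+O(e^{-2s})\big),\qquad\text{where } c_j=B_0'(0)B_j'(0)\mu^{-2M}.
\]
Also $\tau_{Mj}=O(e^{-2s})$. Given $\zeta$ as in \eqref{digits}, let $Q$ be a composition, in any order, of $D+n_{kj}$ copies of $Q_{kj}$ and $D-n_{kj}$ copies of $Q_{Mj}$ for each pair $(k,j)$. Then
\[
Q'=A_0\exp\big(\zeta+O(Me^{-2s})\big),\qquad\text{where } A_0=\prod_{k,j}c_j^{2D}e^{D\tau_{kj}} .
\]
The number $A_0$ does not depend on $\zeta$, and $\log|A_0|=O(M^2)$. If $C_0$ is large, then $|A|\le|A_0|$, so there is $l\ge0$ with $|\mu|^{-l-1}<|A/A_0|\le|\mu|^{-l}$. Take $\zeta=\Log(\mu^lA/A_0)$ and $W=E^l\circ Q$. Since $|W|\le|\mu|^{-l}$, both estimates follow.
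\end{proof}

Finally, we use the assumption that $t_0\in\cA$.

\begin{lem}\label{start}
There are $t_*\in T$, integers $m_0\ge1$ and $r\ge\nu$, and holomorphic functions $h,\kappa$ such that, for $(t,u)$ near $(t_*,0)$,
\[
f_t^{m_0}(\beta+\alpha u)=\Phi_t\big(h(t)+u^r\kappa(t,u)\big),
\]
where $h$ has a simple zero at $t_*$ and $\kappa(t_*,0)\ne0$.
\end{lem}

\begin{proof}
For large $k$, the point $\Phi_t(\mu^{-k}B_{1,t}(0))$ is an iterated preimage of $q(t)$ which differs from $q(t)$ throughout $T$. By Montel's theorem there are $m\ge1$ and $t'\in T$ with $\xi_m(t')=q(t')$, and $\xi_m\not\equiv q$ since $t_0\in\cA$. So near $(t',0)$ we can write
\[
f_t^m(\beta+\alpha u)=\Phi_t\big(h_0(t)+u^r\kappa_0(t,u)\big),
\]
where $r\ge\nu$, $\kappa_0(\cdot,0)\not\equiv0$, and $h_0(t)/B_{1,t}(0)\sim c(t-t')^l$ for some $c\ne0$ and $l\ge1$.

Choose $\eps_k$ with $c\,\eps_k^l\mu(t')^k=1$. Since $k\eps_k\to0$, the functions $\mu(t)^kh_0(t)/B_{1,t}(0)$, evaluated at $t=t'+\eps_kx$, converge locally uniformly to $x^l$. Hence, for large $k$, the function $\mu^kh_0-B_1(0)$ has a simple zero $t_*\ne t'$ close to $t'$, and $\kappa_0(t_*,0)\ne0$. Now define $h$ and $\kappa$ by $h+u^r\kappa=B_1^{-1}\big(\mu^k(h_0+u^r\kappa_0)\big)$.
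\end{proof}

\section{Proof of Theorem \ref{main}}

It is enough to find a suitable parameter in $T\cap\cA$. We pass to a small neighbourhood of $t_*$ and use $h$ as the parameter there. Thus, from now on, $T=D(0,\delta)$ with $\delta\le1$, and
\begin{equation}\label{initial}
f_t^{m_0}(\beta+\alpha u)=\Phi_t\big(t+u^r\kappa(t,u)\big),\qquad|t|,|u|\le\delta,
\end{equation}
where $\kappa$ has no zeros. Put $K_n=|z_n|/\rho_n$. Since $r\ge\nu$, condition (iii) gives
\begin{equation}\label{decay}
|v_n|^rK_{n+1}\le|v_{n-1}|^r\exp(-s_n^3).
\end{equation}
In particular $v_n=O(\exp(-s_n^3/r))$. Note that $s_n\to\infty$.

We also fix \emph{target points} $\hat z_n\in D(z_n,\rho_n/2)$. For Theorem~\ref{main} we only need $\hat z_n=z_n$, but other choices are used in Section~5. All estimates are uniform in the choice of targets.

\subsection*{Branches leading to the critical points}

\begin{lem}\label{gates}
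For large $n$ there are a branch $Y_n$ and a holomorphic family of univalent maps $X_n=X_{n,t}$ on $D(z_n,|z_n|/2)$, both with values in $D(0,2^{-r-4})$, such that $f_t^N(\Phi_t(X_{n,t}(z)))=z$ for some $N=N(n)$. Moreover, if
\[
d_n(t)=X_{n,t}(\hat z_n)-Y_{n,t}(0),
\]
then each of $\rho_n|X_n'(z_n)|$, $|Y_n'(0)|$ and $|d_n|$ is of the form $K_n^{-1}e^{O(s_n)}$.
\end{lem}

\begin{proof}
Put $L=\log|z_n|$ and take a branch of $\log z$ on $D(z_n,|z_n|/2)$ with $|\Im\log z|\le2\pi$. Since $\chi$ is univalent in a half-plane, Koebe's theorem gives $|\chi(\log z)|\le CL^2$ and $|\chi'(\log z)|=L^{O(1)}$. So we can take
\[
X_n(z)=\mu^{-N}\chi(\log z)
\]
with $N=O(\log L)=O(s_n)$ independent of $t$. The definition of $Y_n$ depends on the size of $K_n$.

\medskip\noindent\textbf{Case 1}\; Suppose that $K_n\ge e^{2s_n}$. Fix $R_1<R_0$ with $S(g)\subset D(0,R_1)$. Let $\phi_n$ be the univalent solution of $g\circ\phi_n=\exp$ in $\{\Re\zeta>\log R_1\}$ that maps $\zeta_n=\Log g(y_n)$ to $y_n$. For large $n$ its image omits $D(z_n,\rho_n)$, by (i). So (ii) and Koebe's $1/4$-theorem give
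\[
R_0\rho_ne^{-s_n}\le|\phi_n'(\zeta_n)|\le C\rho_ne^{s_n}.
\]
Let $\zeta(t,w)$ be a holomorphic logarithm of $(\Phi_t(\mu^{-k}w)-\beta)/\alpha$ on $T\times\D$. This quotient equals $g(q)$ at $w=0$. So we can fix $k$, independently of $n$, such that $\zeta$ is bounded and injective in $w$, with $\Re\zeta\ge\log R_0$ and $|\Phi_t(\mu^{-k}w)|>2$. Put $Y_n^0=\phi_n\circ\zeta$. Then $f_t(Y_n^0(w))=\Phi_t(\mu^{-k}w)$ and, by Koebe's theorem,
\[
\rho_n\le|Y^0_n(w)-z_n|\le C\rho_ne^{s_n}<|z_n|/4,\qquad|(Y_n^0)'(0)|=\rho_ne^{O(s_n)} .
\]
Hence $Y_n=X_n\circ Y_n^0$ is a branch. The estimates follow because the difference quotients of $X_n$ on $D(z_n,|z_n|/4)$ are comparable in modulus to $|X_n'(z_n)|$.

\medskip\noindent\textbf{Case 2}\; Suppose that $K_n<e^{2s_n}$, so $K_n=e^{O(s_n)}$. Take $Y_n=E^{r+4}$. The map $X_n$ omits $0$, since $X_n(z)=0$ implies $z=q$. So Koebe's theorem gives $1\ge|d_n|\ge|z_nX_n'(z_n)|/C=e^{O(s_n)}$, as required.
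\end{proof}

\subsection*{Construction of the parameter}

Let $G$ be a branch with values in $D(0,\delta/10)$. By Cauchy's estimate, $|\partial G/\partial t|\le1/9$ for $|t|\le\delta/10$. So there is a unique $t'$ with $t'=G_{t'}(0)$, which we call the \emph{centre} of $G$, and
\begin{equation}\label{centre}
t=G_t(w)\quad\text{implies}\quad|t-t'|\le\tfrac98|G_{t'}(w)-t'|.
\end{equation}
The centre lies in $\cA$. Indeed, $w(t)=G_t^{-1}(t)$ has a simple zero at $t'$, and by \eqref{initial} there is $m$ such that $\xi_{m+k}(t)=\Phi_t(\mu^kw(t))$ for all $k\ge0$. At $t'$ these functions all take the value $q(t')$ and their derivatives are unbounded.

We also need the following consequence of the Schwarz--Pick lemma, applied to $\log u$. If $u:T\to\D\setminus\{0\}$ is holomorphic, then
\begin{equation}\label{harnack}
|\log u(t)-\log u(t')|\le C|t-t'|\log\frac1{|u(t')|},\qquad|t|,|t'|\le\delta/10.
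\end{equation}

We now define, for $n\ge n_0$, branches $G_n$ with values in $D(0,\delta/10)$ whose centres $t_n$ satisfy
\begin{equation}\label{IH}
|G_{n,t_n}'(0)|\ge|v_{n-1}|^r\exp(-s_n^2).
\end{equation}
Here $n_0$ is so large that all the estimates below hold for $n\ge n_0$. We start with $G_{n_0}=E^l$, where $l$ is a fixed integer with $2^{-l}<\delta/10$.

Suppose that $G_n$ has been defined. Put $S_n=s_n^{5/4}$ and
\[
A_n=\frac{v_n^r\,\kappa(t_n,0)}{d_{n+1}(t_n)},\qquad A=\frac{A_n}{G_{n,t_n}'(0)}.
\]
By Lemma~\ref{gates}, $|A_n|=|v_n|^rK_{n+1}e^{O(s_n)}$. So \eqref{decay} and \eqref{IH} give
\begin{equation}\label{Asmall}
|A_n|\le|A|\le\exp(-s_n^3/2).
\end{equation}
Since $C_0S_n^2\le s_n^3/4$, we can apply Lemma~\ref{tune} with $t=t_n$, $s=S_n$ and this $A$ to obtain a branch $W_n$. Define
\[
H_n=G_n\circ W_n,\qquad G_{n+1}=H_n\circ Y_{n+1}\circ E^{\lceil2S_n\rceil}.
\]
At the parameter $t_n$ we have $|W_n|\le|A|\exp(s_n^3/4)\le\exp(-s_n^3/4)$. By Koebe's theorem and \eqref{Asmall}, for $w\in\D$,
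\[
H_{n,t_n}'(w)=A_n(1+O(e^{-S_n}))\quad\text{and}\quad|H_{n,t_n}(w)-t_n|\le2|A_n|\exp(s_n^3/4)\le2|A_n|^{1/2}.
\]

Let $t$ be any parameter such that $t\in H_{n,t}(\D)$. By \eqref{centre}, applied to $G_n$,
\begin{equation}\label{window}
|t-t_n|\le3|A_n|^{1/2}.
\end{equation}
We apply \eqref{harnack} to the functions $t\mapsto H_{n,t}'(w)$, for $|w|\le1/2$, and $t\mapsto e^{-Cs_n}K_{n+1}d_{n+1}(t)$. By \eqref{Asmall}, both $|A_n|^{1/2}\log(1/|A_n|)$ and $|A_n|^{1/2}s_n$ are $O(e^{-S_n})$, and so is $v_n$. Therefore
\begin{align}
H_{n,t}'(w)&=A_n(1+O(e^{-S_n})),&&|w|\le1/2,\label{Hder}\\
v_n^r\,\kappa(t,u)&=A_nd_{n+1}(t)(1+O(e^{-S_n})),&&|u|\le2|v_n|.\label{match}
\end{align}
In particular this applies to $t=t_{n+1}$. So
\[
|G_{n+1,t_{n+1}}'(0)|=|A_n|K_{n+1}^{-1}e^{O(S_n)}=|v_n|^re^{O(S_n)}\ge|v_n|^r\exp(-s_{n+1}^2),
\]
which completes the induction.

For $m>n$ we have $t_m=H_{n,t_m}(Y_{n+1,t_m}(w))$ for some $w$ with $|w|\le e^{-S_n}$. By \eqref{window}, the centres converge to a parameter $t$, which lies in the closed set $\cA$. \emph{We fix this $t$ from now on and write $f=f_t$.} Letting $m\to\infty$ gives $t=H_n(\omega_n)$, where $\omega_n=Y_{n+1}(w)$ for some $|w|\le e^{-S_n}$. So \eqref{Hder} and \eqref{match} hold at $t$ for every $n\ge n_0$. Also, by Lemma~\ref{gates},
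\begin{equation}\label{omega}
\omega_n=Y_{n+1}(0)+O(\eta_n|d_{n+1}|),\qquad\text{where }\eta_n=e^{-S_n/2}.
\end{equation}

\subsection*{The wandering domain}

Let $z\in D(z_n,\rho_n)$. By \eqref{initial} with $u=g(z)$, and \eqref{match},
\[
f^{m_0+1}(z)=\Phi(t+A_nx),\qquad\text{where } x=d_{n+1}\big((g(z)/v_n)^r+O(\eta_n)\big).
\]
Here $|x|\le1/8$, by (i) and because $|d_{n+1}|\le2^{-r-3}$. By \eqref{Hder}, for $|w|\le1/2$ we have $H_n(w)-t=A_n(w-\omega_n)(1+O(\eta_n))$. Rouch\'e's theorem in $D(\omega_n,1/4)$ now gives a point $\Theta_n(z)=\omega_n+x(1+O(\eta_n))$ with $H_n(\Theta_n(z))=t+A_nx$. By \eqref{omega} and the definition of $d_{n+1}$,
\begin{equation}\label{Theta}
\Theta_n(z)=X_{n+1}(\hat z_{n+1})+d_{n+1}\big((g(z)/v_n)^r-1+O(\eta_n)\big).
\end{equation}
Since $H_n$ is a branch, an iterate of $f$ that does not depend on $z$ maps $z$ to $\Phi(\Theta_n(z))$. So, by Lemma~\ref{gates}, there is an iterate $R_n$ of $f$ such that
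\begin{equation}\label{return}
R_n(z)=X_{n+1}^{-1}(\Theta_n(z))\quad\text{whenever $\Theta_n(z)$ lies in the image of $X_{n+1}$.}
\end{equation}

\begin{lem}\label{wander}
Suppose that $V$ is a domain and that $R_{n-1}\circ\dots\circ R_N(V)\subset D(z_n,\rho_n)$ for all $n>N$. Then $V$ lies in an oscillating wandering domain of $f$, on which a subsequence of the iterates tends to $\beta$.
\end{lem}

\begin{proof}
One subsequence of the iterates tends to $\infty$ on $V$ and, by (i), another tends to $\beta$. So $V$ contains no periodic points. Since these are dense in $J(f)$, we have $V\subset F(f)$. In a periodic or preperiodic Fatou component of an entire function every orbit is bounded or tends to $\infty$; see \cite{Ber}. So the component containing $V$ is wandering, and it is oscillating.
\end{proof}

Now take $\hat z_n=z_n$ and put $D_n=D(z_n,\rho_ne^{-Ms_n})$, where $M$ is a constant to be chosen. Since $g'(z_n)=0$, condition (i) and Schwarz's lemma give $|g/v_n-1|\le e^{-2Ms_n}$ on $D_n$. By \eqref{Theta} and Lemma~\ref{gates}, there is $C$, independent of $M$, such that
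\[
|\Theta_n(z)-X_{n+1}(z_{n+1})|\le K_{n+1}^{-1}e^{Cs_n}\big(e^{-2Ms_n}+\eta_n\big),\qquad z\in D_n,
\]
while $X_{n+1}(D_{n+1})$ contains the disc about $X_{n+1}(z_{n+1})$ of radius $K_{n+1}^{-1}e^{-Cs_n}e^{-3Ms_n/2}$. Take $M>4C$. Since $S_n/s_n\to\infty$, it follows from \eqref{return} that $R_n(D_n)\subset D_{n+1}$ for all large $n$. By Lemma~\ref{wander}, this completes the proof of Theorem~\ref{main}.

\section{Proof of Theorem \ref{families}}

Each family has the form $\lambda g$ with $g(0)=1$, or the form $g+a$.

\subsection*{The singular set and the activity locus}

Each of $(\sin z/z)^p$, $e^{-z^2}\cos z$ and $\Xi$ is a locally uniform limit of polynomials whose zeros lie in the strip $|\Im z|\le1/2$. By the Gauss--Lucas theorem its critical points lie in this strip, on which the function is bounded. The critical values of $(\sin\sqrt z/\sqrt z)^p$ are among those of $(\sin z/z)^p$. All the functions have finite order, and so finitely many asymptotic values by the Denjoy--Carleman--Ahlfors theorem. Hence they belong to $\cB$.

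For small $\lambda$, the function $\lambda g$ maps $\D$ into $D(0,1/2)$. For $a$ near a large positive number, $g+a$ maps $D(a,1/2)$ into $D(a,1/4)$. So in every case $(\xi_m)$ converges to a fixed point on an open set of parameters. If $\cA$ were empty, then by Vitali's theorem $(\xi_m)$ would converge on $\Lambda$ to a function $\xi$, which extends to an entire function, with
\[
\xi(\lambda)=\lambda g(\xi(\lambda))\qquad\text{or}\qquad\xi(a)=g(\xi(a))+a .
\]
In the first case $g(\xi(\lambda))\neq0$, since $g(0)=1$. So in both cases $\xi$ is injective on $\Lambda$, and hence affine. Then $g$ is rational, a contradiction. Thus $\cA\ne\emptyset$, and it remains to verify (i)--(iii).

\subsection*{Powers of $\sin z/z$}

Let $g(z)=(\sin z/z)^p$. In (a) we have $\beta=0$ and $g'(0)=0$, so we take $\nu=2$. In (b) we take $\nu=1$. In both cases $\nu p\ge4$.

The positive solutions of $\tan z=z$ are critical points of $g$, and they have bounded gaps. Choose such points $z_n$ with
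\[
L_n=\log z_n=2^n-(3/2)^n+O(1),
\]
and put $s_n=2n$. Then $|v_n|=(1+z_n^2)^{-p/2}$ and
\begin{equation}\label{cos}
\frac{g(z_n+\zeta)}{v_n}=\Big(\frac{\cos\zeta+z_n^{-1}\sin\zeta}{1+\zeta/z_n}\Big)^p=\cos^p\zeta+O(1/z_n),\qquad|\zeta|\le1 .
\end{equation}
So (i) holds with $\rho_n=\rho$, for any sufficiently small constant $\rho$. Choose $y_n$ in the upper half-plane with $\Re y_n=z_n+4^n$ and $|g(y_n)|=R_0$. Then $\Im y_n=L_n+O(1)$, so
\begin{equation}\label{yn}
y_n=z_n+4^n+O(2^n)\quad\text{and}\quad|g'(y_n)|=pR_0|\cot y_n-1/y_n|\to pR_0 .
\end{equation}
This gives (ii). Finally,
\[
\nu\log\Big|\frac{v_{n-1}}{v_n}\Big|-\log\frac{z_{n+1}}\rho\ge4(L_n-L_{n-1})-L_{n+1}+O(1)=\frac16\Big(\frac32\Big)^n+O(1),
\]
which gives (iii). For $(\sin\sqrt z/\sqrt z)^p$ the same estimates verify (i)--(iii) with $z_n,y_n,\rho_n$ replaced by $z_n^2,y_n^2,\rho z_n$.

\subsection*{Exponentially decaying functions}

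For the functions in (c) we find critical points $z_n$ comparable to $4^n$, and constants $c,C>0$, such that
\begin{equation}\label{expo}
|g|\le z_n^C|v_n|\ \text{ on }D(z_n,1/z_n),\qquad|v_{n-1}/v_n|\ge\exp(c\,4^n).
\end{equation}
Then (i) holds with $\rho_n=z_n^{-C-2}$, by Schwarz's lemma. Conditions (ii) and (iii) hold with $\nu=1$, with $y_n$ independent of $n$, and with $s_n$ a large multiple of $n$.

For $e^{-z^2}\cos z$, take a solution $z_n\in[4^n,2\cdot4^n]$ of $\tan z=-2z$. Then $|v_n|=e^{-z_n^2}(1+4z_n^2)^{-1/2}$, and \eqref{expo} follows.

For $\Xi$ we use three classical facts, valid for large $x$; they follow from Stirling's formula and \cite[Chapter~V, Theorem~9.7 and Chapter~X]{Tit}. First, $|\Xi(x+iy)|\le x^Ce^{-\pi x/4}$ for $|y|\le1$. Second, $|\Xi|\ge x^{-C}e^{-\pi x/4}$ at some point of $(x,x+1)$. Third, $\Xi$ has a zero in $[x,2x]$. Take a zero $x_n\in[4^n,2\cdot4^n]$, and let $z_n$ maximise $|\Xi|$ on $[x_n,\infty)$. Since $\Xi$ is real on $\R$, this is a critical point. Moreover $|v_n|=x_n^{O(1)}e^{-\pi x_n/4}$ and $z_n=x_n+O(\log x_n)$, so \eqref{expo} holds. This completes the proof of Theorem~\ref{families}.

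\section{Preliminary results for Theorem \ref{types}}

We first recall the classification from \cite[Theorems A and C]{BEFRS}. We write $\dist_V$ for the hyperbolic distance in a domain $V$.

\begin{thm}\label{class}
Let $V$ be a simply connected wandering domain of a transcendental entire function $f$, and let $V_m$ be the Fatou component containing $f^m(V)$. Exactly one of the following holds for all pairs $z,z'\in V$ whose orbits never coincide: the sequence $\dist_{V_m}(f^m(z),f^m(z'))$
\begin{itemize}
\item[\rm(1)] tends to $0$ (\emph{contracting});
\item[\rm(2)] tends to a positive limit which it never attains (\emph{semi-contracting});
\item[\rm(3)] is a positive constant from some index on, the same for all pairs (\emph{eventually isometric}).
\end{itemize}
Also, exactly one of the following holds for all $z\in V$: the Euclidean distance $\dist(f^m(z),\partial V_m)$
\begin{itemize}
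\item[\rm(a)] is bounded away from $0$;
\item[\rm(b)] has lower limit $0$ and positive upper limit (\emph{bungee});
\item[\rm(c)] tends to $0$ (\emph{convergence to the boundary}).
\end{itemize}
\end{thm}

Since the $V_m$ are disjoint, $\dist(f^m(z),\partial V_m)\to0$ along any subsequence on which $f^m(z)$ is bounded. So (a) is impossible for oscillating domains, which leaves six types. We shall use the standard estimate, for a simply connected domain $V\ne\C$,
\begin{equation}\label{hyp}
\dist_V(w,w')\ge\frac12\log\Big(1+\frac{|w-w'|}{\dist(w,\partial V)}\Big).
\end{equation}

From now on $g(z)=(\sin z/z)^2$ and $f=\lambda g$, with $z_n,y_n,s_n$ and $\rho$ as in Section~4. The integer $r$ from Lemma~\ref{start} does not depend on these data, so we may take $\rho$ small in terms of $r$. Given any sequence $(c_n)$ in $\overline\D$, we carry out the construction in Section~3 with the targets
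\[
\hat z_{n+1}=z_{n+1}+\sigma_{n+1}c_n,\qquad\text{where }\sigma_n=4^{-n-2}/r .
\]
This gives $\lambda\in\cA$ in any prescribed open set meeting $\cA$. The next lemma shows that the rescaled return maps
\[
P_n(w)=\frac{R_n(z_n+\sigma_nw)-z_{n+1}}{\sigma_{n+1}}
\]
follow the prescribed sequence of quadratic polynomials $w^2+c_n$.

\begin{lem}\label{quad}
There are $C_1$ and $n_1$, independent of $(c_n)$, such that, for $n\ge n_1$, we have $\sigma_n\le\rho/12$ and
\[
|P_n(w)-w^2-c_n|\le C_12^{-n}\ \text{ for }|w|\le4,\qquad|P_n(w)|\ge|w|^2/2\ \text{ for }3\le|w|<\rho/\sigma_n .
\]
\end{lem}

\begin{proof}
We are in Case~1 of Lemma~\ref{gates}, and $\phi_n'(\zeta_n)$ is bounded, by \eqref{yn}. So $\hat y=Y_{n+1}^0(0)$ satisfies $\hat y=y_{n+1}+O(1)$, and hence $\hat y-\hat z_{n+1}=4^{n+1}(1+O(2^{-n}))$. By Koebe's theorem, the difference quotients of $X_{n+1}$ on $D(z_{n+1},5^n)$ equal $X_{n+1}'(z_{n+1})(1+O(\eta_n))$. Since $d_{n+1}=X_{n+1}(\hat z_{n+1})-X_{n+1}(\hat y)$, it follows from \eqref{Theta}, \eqref{return} and \eqref{cos} that
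\[
R_n(z_n+\zeta)=\hat z_{n+1}+(\hat y-\hat z_{n+1})\big(1-\cos^{2r}\zeta+O(\eta_n)\big),\qquad|\zeta|<\rho .
\]
Now $1-\cos^{2r}\zeta=r\zeta^2(1+O(\zeta^2))$ and $4^{n+1}r\sigma_n^2=\sigma_{n+1}$, and $\eta_n$ decays faster than any exponential. Therefore
\[
P_n(w)=c_n+w^2\big(1+O(2^{-n})+O(\sigma_n^2|w|^2)\big)+O(2^{-n}),\qquad|w|<\rho/\sigma_n ,
\]
where the constant in $O(\sigma_n^2|w|^2)$ depends only on $r$. Both estimates follow if $\rho$ is small.
\end{proof}

By Rouch\'e's theorem, after increasing $n_1$, the map $P_n$ is proper of degree $2$ from $D(0,3)\cap P_n^{-1}(D(0,3))$ onto $D(0,3)$. Its only critical point there is $0$, since $f'(z_n)=0$. Let $\cK_n$ be the compact set of points $w$ such that $w,\ P_n(w),\ P_{n+1}(P_n(w)),\dots$ all lie in $\overline{D(0,3)}$. Then $P_n$ maps each component of $\operatorname{int}\cK_n$ properly onto a component of $\operatorname{int}\cK_{n+1}$.

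\begin{lem}\label{comp}
Let $N\ge n_1$, let $U_N$ be a component of $\operatorname{int}\cK_N$, and put $U_{n+1}=P_n(U_n)$ for $n\ge N$.
\begin{itemize}
\item[\rm(a)] The sets $z_n+\sigma_nU_n$ are bounded, simply connected, oscillating wandering domains of $f$, and their orbits converge to the boundary.
\item[\rm(b)] Their images under $z\mapsto z^2$ are bounded, simply connected, oscillating wandering domains of $\tilde f(z)=\lambda^2(\sin\sqrt z/\sqrt z)^4$, of the same type {\rm(1)}, {\rm(2)} or {\rm(3)}. They have bungee behaviour if some orbit $w_n\in U_n$ satisfies $\limsup\dist(w_n,\partial U_n)>0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By Lemma~\ref{wander}, $z_N+\sigma_NU_N$ lies in an oscillating wandering domain $V$ with $0$ as a limit function. So $0\in J(f)$, and hence the zeros of $g$ lie in $J(f)$. Each $z_n$ is within distance $2$ of such a zero.

Suppose that $V\ne z_N+\sigma_NU_N$. Then $V$ contains points $z_N+\sigma_Nw$ and $z_N+\sigma_Nw'$ at arbitrarily small hyperbolic distance, with $w\in\cK_N$ and $w'\notin\cK_N$. By Lemma~\ref{quad}, once the orbit of $w'$ has left $\overline{D(0,3)}$ its modulus grows doubly exponentially, until it exceeds $\rho/(2\sigma_n)$ at some time $n$. The images of our two points at that time lie in $\overline{D(z_n,\rho/4)}$ and outside $D(z_n,\rho/2)$ respectively. By \eqref{hyp}, their hyperbolic distance is bounded below by a constant depending only on $\rho$. This contradicts the Schwarz--Pick lemma. So $V=z_N+\sigma_NU_N$, and the same argument applies to every $U_n$.

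Let $(\zeta_m)$ be an orbit starting in $V$, and let $r_m$ be the conformal radius of $V_m$ at $\zeta_m$. This is comparable to $\dist(\zeta_m,\partial V_m)$, and $r_{m+1}\ge|f'(\zeta_m)|\,r_m$. We have $r_m\to0$ along the times at which $\zeta_m$ lies in a given bounded set, and along the times at which it lies in one of the sets $z_n+\sigma_nU_n$. So it is enough to show that $|f'(\zeta_m)|\ge1$ at all other times, provided that $|\zeta_m|$ is large.

After leaving $z_n+\sigma_nU_n$, the orbit takes $m_0+1$ steps to points of a fixed bounded set. It then retraces the factors $E,B_0,B_1,B_2,Y_k$ of $H_n$, and finally $X_{n+1}$. The factors $E,B_0,B_1,B_2$ keep the orbit in a fixed bounded set. Each point contributed by $X_{n+1}$, or by $Y_k=X_k\circ Y_k^0$, either lies in a fixed bounded set or satisfies $|f|>2$, by Lemma~\ref{lin}(b) and the definition of $Y_k^0$. Finally, if $|\zeta|$ is large and $|f(\zeta)|>2$, then $|\Im\zeta|$ is large, so $|f'(\zeta)|=2|f(\zeta)|\,|\cot\zeta-1/\zeta|\ge1$.

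(b) Since $\tilde f(z^2)=f(z)^2$, we have $z\in F(f)$ if and only if $z^2\in F(\tilde f)$. Squaring is univalent near the closure of $z_n+\sigma_nU_n$, so it maps this domain conformally onto a Fatou component of $\tilde f$. Orbits in this component are neither bounded nor escaping, so it is an oscillating wandering domain. The sequences of hyperbolic distances in Theorem~\ref{class} are monotone, and they agree for $f$ and $\tilde f$ at the return times, so the types agree. The last claim holds because $z_n\sigma_n\to\infty$.
\end{proof}

Two of our examples use a Siegel disc. Let $\theta=\pi(\sqrt5-1)$ and
\[
c(h)=\tfrac12e^{i\theta+h}-\tfrac14e^{2(i\theta+h)},
\]
so that $w^2+c(h)$ has the fixed point $e^{i\theta+h}/2$ with multiplier $e^{i\theta+h}$. Then $|c(0)|\le3/4$, and $P(w)=w^2+c(0)$ has a Siegel disc $\Delta\subset D(0,2)$. By the theorem of Douady, Ghys, Herman and \'Swi\k{a}tek (see \cite{Dou}), the critical point $0$, and hence also $c(0)$, lies on $\partial\Delta$. Let $\phi:\Delta\to\D$ be conformal with $\phi\circ P=e^{i\theta}\phi$, and write $\Delta(x)=\{w\in\Delta:|\phi(w)|<x\}$.

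\begin{lem}\label{siegel}
Let $a\ge0$, $0<x<e^{-a}$ and $\tau>0$. There are $\eps>0$ and $M_0$ with the following property. If $M\ge M_0$ and the maps $Q_1,\dots,Q_M$ satisfy
\[
\sum_{k=1}^M\sup_{w\in\Delta}|Q_k(w)-w^2-c(a/M)|\le\eps,
\]
then, for $w_0\in\overline{\Delta(x)}$ and $1\le k\le M$, the points $w_k=Q_k(w_{k-1})$ lie in $\Delta$ and
\[
|\phi(w_k)-e^{k(i\theta+a/M)}\phi(w_0)|\le\tau .
\]
In particular, when $a=0$ this also applies to infinite sequences of maps.
\end{lem}

\begin{proof}
Put $h=a/M$ and $Q(w)=w^2+c(h)$. As $h\to0$, we have, locally uniformly in $\D$,
\[
\phi\circ Q\circ\phi^{-1}(\zeta)=e^{i\theta}\Big(\zeta+h\sum_{j\ge0}b_j\zeta^j\Big)+O(h^2),
\]
and comparing multipliers shows that $b_1=1$. Since $\theta/2\pi$ is Diophantine, the series
\[
\Gamma(\zeta)=\sum_{j\ne1}\frac{b_j\zeta^j}{1-e^{i(j-1)\theta}}
\]
converges in $\D$. Fix $x'\in(e^ax,1)$. The function $u=\phi+h\,\Gamma\circ\phi$ satisfies $u\circ Q=e^{i\theta+h}u+O(h^2)$ on $\overline{\Delta(x')}$. So, as long as $w_0,\dots,w_{k-1}\in\Delta(x')$,
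\[
|u(w_k)-e^{k(i\theta+h)}u(w_0)|\le Ce^a(Mh^2+\eps).
\]
Since $u-\phi=O(h)$ and $Mh^2=a^2/M$, the result follows by induction on $k$, for small $\eps$ and large $M_0$.
\end{proof}

\section{Proof of Theorem \ref{types}}

Each of the following examples specifies a sequence $(c_n)$, and gives components $U_n$ and an orbit $w_n\in U_n$ with $\limsup\dist(w_n,\partial U_n)>0$. By Lemma~\ref{comp}, each example then provides two wandering domains: one for $f$, with behaviour (c) of Theorem~\ref{class}, and one for $\tilde f$, with behaviour (b). Together they prove Theorem~\ref{types}.

\begin{ex}[\bf Contracting domains]
There is a sequence $(c_n)$ for which these domains are contracting.
\end{ex}

\begin{proof}
Take $c_n=0$. For large $n$, the map $P_n$ sends $D(0,1/4)$ into $D(0,1/8)$. Let $U_n$ be the component of $\operatorname{int}\cK_n$ containing $D(0,1/4)$. The maps $P_n$ contract the hyperbolic metric of $D(0,1/4)$ by a uniform factor, and this metric dominates that of $U_n$. So the domains are contracting. Orbits in $D(0,1/8)$ stay at distance at least $1/8$ from $\partial U_n$.
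\end{proof}

\begin{ex}[\bf Semi-contracting domains]
There is a sequence $(c_n)$ for which these domains are semi-contracting.
\end{ex}

\begin{proof}
Take $c_n=c(0)$, except at times $N_1<N_2<\cdots$, when $c_{N_j}=\gamma_j\in\Delta\cap\D$. Given $\gamma_j$, choose $x_j\in(3/4,1)$ with $\gamma_j\in\Delta(x_j)$. Since $c(0)\in\partial\Delta$, we can choose $\gamma_j\to c(0)$ and $N_j\to\infty$ inductively, so quickly that Lemma~\ref{quad} ensures both that $P_{N_j}(0)\in\Delta(x_j)$ and that $\sum_{n>N_j}\sup_\Delta|P_n-P|$ is small enough for Lemma~\ref{siegel} to apply with $a=0$, $x=x_j$ and $\tau=1/10$. Then $\Delta(x_j)\subset\cK_n$ for all $n>N_j$.

Fix $N>N_1$. For $n\ge N$, let $U_n$ be the component of $\operatorname{int}\cK_n$ containing $\Delta(3/4)$. The orbits $w_n$ and $w_n'$ that start from $\phi^{-1}(0)$ and $\phi^{-1}(1/2)$ at time $N$ satisfy
\[
|\phi(w_n)|\le1/10,\qquad2/5\le|\phi(w_n')|\le3/5 .
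\]
So $P_n(U_n)=U_{n+1}$, and $\dist(w_n,\partial U_n)$ is bounded below. Since $U_n\subset D(0,3)$, the distances $\dist_{U_n}(w_n,w_n')$ are also bounded below, so the domains are not contracting.

For $n=N_j$, the domain $U_{n+1}\supset\Delta(x_j)$ contains the critical value $P_n(0)$. Hence $P_n:U_n\to U_{n+1}$ has degree $2$ and strictly decreases hyperbolic distances. So the domains are not eventually isometric, and by Theorem~\ref{class} they are semi-contracting.
\end{proof}

\begin{ex}[\bf Eventually isometric domains]
There is a sequence $(c_n)$ for which these domains are eventually isometric.
\end{ex}

\begin{proof}
Here we make the fixed point slightly repelling, to keep the critical point out of $U_n$. For $j\ge1$, put
\[
x_j=\exp(-2^{-j}),\qquad a_j=3\cdot2^{-j-2},\qquad\tau_j=2^{-j-4},
\]
so that $x_{j+1}+\tau_j<e^{a_j}x_j<1$. Let $c_n=0$ for $n<N_1$, and
\[
c_n=c\Big(\frac{a_j}{N_{j+1}-N_j}\Big),\qquad N_j\le n<N_{j+1}.
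\]
By Lemma~\ref{quad}, we can choose $(N_j)$ increasing so quickly that $|c_n|\le1$ and, for each $j$, Lemma~\ref{siegel} applies to the maps $P_n$, $N_j\le n<N_{j+1}$, with $a=a_j$, $x=x_j$ and $\tau=\tau_j$.

Since $\sum a_j$ and $\sum\tau_j$ converge, there is $j_0$ such that orbits starting in $\Delta(3/4)$ at a time $N_j$ with $j\ge j_0$ remain in $\Delta(4/5)$, and the orbit $w_n$ starting from $\phi^{-1}(0)$ at time $N_{j_0}$ remains in $\Delta(1/10)$. Let $U_n$ be the component of $\operatorname{int}\cK_n$ containing $w_n$. Then $U_{N_j}\supset\Delta(3/4)$, so $\dist(w_{N_j},\partial U_{N_j})$ is bounded below.

We claim that $U_{N_j}\subset\Delta(x_j)$ for $j\ge j_0$. If not, there is a path in $U_{N_j}\cap\overline{\Delta(x_j)}$ from $w_{N_j}$ to $\partial\Delta(x_j)$, of finite hyperbolic length $\ell$ in $U_{N_j}$. By Lemma~\ref{siegel}, its image at time $N_{j+1}$ ends outside $\overline{\Delta(x_{j+1})}$. So an initial part of this image is a path of the same kind, of length at most $\ell$. By induction, for every $k\ge j$ there is $w_k'\in\partial\Delta(x_k)\cap U_{N_k}$ with
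\begin{equation}\label{ell}
\dist_{U_{N_k}}(w_{N_k},w_k')\le\ell .
\end{equation}
Now $\dist(w_k',\partial\Delta)\to0$. Every point of the compact set $\partial\Delta\subset J(P)$ is a limit of points that escape under $P$. Each such escaping point lies outside $\cK_n$ for large $n$, since $P_n\to P$ uniformly on $\overline{D(0,4)}$. Hence $\dist(w_k',\partial U_{N_k})\to0$. By \eqref{hyp} this contradicts \eqref{ell}, which proves the claim.

It follows from the claim and Lemma~\ref{siegel} that $U_n\subset\Delta$ for all $n\ge N_{j_0}$. Since $0\notin\Delta$, each $P_n:U_n\to U_{n+1}$ is a proper map between simply connected domains with no critical points, and so it is conformal. Thus the domains are eventually isometric.
\end{proof}

\end{document}
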